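\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\psl}{\widetilde{\mathrm{PSL}}_2(\R)}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmU}{\mathrm{U}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Compact CMC surfaces of higher genus]{Compact constant mean curvature surfaces of higher genus in $\nil$, $\psl$ and $\h^2\times\R$}
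\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact immersed surfaces of every genus $g\geqslant2$ and of every supercritical constant mean curvature in the Heisenberg group $\nil$ and in $\psl$, for all metrics with a $4$-dimensional isometry group. In $\h^2\times\R$ we obtain every genus $g\geqslant3$. The range of mean curvatures is optimal, and each value is taken by infinitely many non-congruent surfaces of each genus. The construction of such surfaces was proposed as an open problem by Fern\'andez and Mira.
\end{abstract}

\maketitle

\section{Introduction}

A compact constant mean curvature (CMC) surface in $\R^3$ is a round sphere if it has genus zero or if it is embedded. For immersed surfaces every genus occurs. Wente \cite{W} found tori, and Kapouleas found surfaces of every genus $g\geqslant3$ \cite{K1} and later, by fusing Wente tori, of genus $2$ \cite{K2}. Since $\R^3$ has dilations, the value of the mean curvature plays no role in these results.

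This value does matter in the homogeneous manifolds $\E^3(\kappa,\tau)$ with $\kappa\leqslant0$, which besides $\R^3$ are $\h^2(\kappa)\times\R$, $\nil$ and $\psl$. A compact CMC $H$ surface must have $|H|$ larger than the \emph{critical} value $\sqrt{-\kappa}/2$. At the critical value, local graphs are described by a harmonic Gauss map \cite{DFM}. Above it, Abresch and Rosenberg \cite{AR} proved that the compact surfaces of genus zero are the rotational spheres. Espinar and Mira \cite{EM} recently proved that in $\nil$ these spheres are also the only compact weakly stable CMC surfaces.

Fern\'andez and Mira \cite[Section 4.5]{FM} list the construction of compact immersed CMC surfaces of higher genus, for $\kappa\leqslant0$, among the important open problems of the theory. Examples are known when $\kappa>0$ (see for instance \cite{MT}), but we know of no example of genus at least $2$ in $\h^2\times\R$, $\nil$ or $\psl$. We prove the following.

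\begin{thmintro}
Let $\kappa\leqslant0$ and $H>\sqrt{-\kappa}/2$. Let $g\geqslant2$ if $\tau\neq0$, and $g\geqslant3$ if $\tau=0$. Then $\E^3(\kappa,\tau)$ contains compact connected oriented immersed CMC $H$ surfaces of genus $g$, without boundary, of arbitrarily large area.
\end{thmintro}

Thus, for these genera, a compact CMC $H$ surface of genus $g$ exists if and only if $4H^2+\kappa>0$. The method does not give tori, nor genus $2$ in $\h^2\times\R$. It also says nothing about embedded surfaces.

Two natural methods seem insufficient here. A perturbation of Euclidean examples can only reach large values of $H$. Loop group descriptions exist in $\nil$ \cite{B,DIK}, but they leave the period problem in higher genus unsolved.

We join CMC $H$ spheres of $\E^3(\kappa,\tau)$ by small catenoidal necks. The spheres have a fixed size, and need not be close to round ones. The steps are:
\begin{itemize}
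\item to describe balanced chains of tangent spheres, by means of a Gauss map of the sphere which is compatible with the ambient isometries;
\item to prove a gluing theorem whose constants do not depend on the number of spheres;
\item to close up networks of long chains.
\end{itemize}
When $\tau\neq0$ the chains wind like helices, so several of them can connect the same two spheres. This is why genus $2$ is accessible. A neck of size $\eps$ changes the length of a chain by about $2\eps\log(1/|\eps|)$, while our errors are $O(|\eps|)$ per sphere. Together with Dirichlet's approximation theorem, this logarithm is enough to control the accumulated error.

The general scheme is that of Kapouleas \cite{K1}: balanced graphs, necks of both signs, and long edges that absorb a mismatch of lengths (see also \cite{JP}). Weighted estimates on catenoidal necks are used as in \cite{MPP}, and the flux formula comes from \cite{KKS}. Chains of spheres of large mean curvature in Riemannian manifolds were glued in \cite{BM}.

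Section \ref{sec:E} fixes the notation and Section \ref{sec:spheres} studies tangent spheres. The gluing theorem is proved in Section \ref{sec:gluing}, and Section \ref{sec:chains} explains how it is applied to long chains. The Theorem is proved in Section \ref{sec:twisted} for $\tau\neq0$ and in Section \ref{sec:product} for $\tau=0$.

\section{The manifolds $\E^3(\kappa,\tau)$} \label{sec:E}

We fix $\kappa\leqslant0$, $\tau\in\R$ and $H>\sqrt{-\kappa}/2$. Following \cite{D,DFM}, we let $\E=\E^3(\kappa,\tau)$ be the set of $(\zeta,x_3)\in\C\times\R$ with $1+\kappa|\zeta|^2/4>0$, endowed with the metric
$$\Lambda^2|\rmd\zeta|^2+\big(\rmd x_3-\tau\Lambda\im(\bar\zeta\,\rmd\zeta)\big)^2,\qquad\Lambda=\frac1{1+\kappa|\zeta|^2/4}.$$
With $\zeta=x_1+ix_2$, an orthonormal frame is
$$V_1=\Lambda^{-1}\partial_1-\tau x_2\partial_3,\qquad V_2=\Lambda^{-1}\partial_2+\tau x_1\partial_3,\qquad V_3=\xi=\partial_3.$$
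We write $X=X_1V_1+X_2V_2+\nu\xi$ as $(X_h,\nu)$ with $X_h=X_1+iX_2$, and call $\nu$ the \emph{slope} of $X$.

The identity component of the isometry group contains the rotations about vertical lines. It acts simply transitively on the unit vectors of any given slope in $(-1,1)$. Half-turns about horizontal geodesics are isometries too.

The Killing fields are spanned by $\xi$, the rotation field about the $x_3$-axis, and the fields
$$K_w=\Big(\Lambda\big(w+\tfrac\kappa4\bar w\zeta^2\big),\ 2\tau\Lambda\im(\bar w\zeta)\Big),\qquad w\in\C.$$
The span of $\xi$ and the $K_w$ is invariant under the isometries fixing the origin. Moving it by isometries, we attach to every $o\in\E$ and $A\in\rmT_o\E$ a Killing field $K_A$, linear in $A$, with $K_A(o)=A$.

The \emph{momentum} of a vector $X$ in the unit tangent bundle $\rmU\E$ is the linear form $\mu_X(K)=\langle K,X\rangle$ on Killing fields. We have
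\begin{equation} \label{momentum}
\mu_X(K_w)=\Lambda\re\Big(\bar w\big(X_h+\tfrac\kappa4\zeta^2\bar X_h-2i\tau\nu\zeta\big)\Big).
\end{equation}
We denote by $\lambda$ the Liouville form of $\rmU\E$: along a curve of unit vectors $X(t)$ based at $x(t)$, its value is $\langle X,\dot x\rangle$. The geodesic flow $\mathrm g_t$ preserves momenta, and the pullback of $\lambda$ by $(X,t)\mapsto\mathrm g_t(X)$ is $\lambda+\rmd t$.

\section{Tangent spheres} \label{sec:spheres}

\subsection{The Gauss map of the sphere}

The rotational CMC $H$ sphere centred at the origin (see \cite{T}) is the union of two graphs $x_3=\pm F(|\zeta|)$ over $|\zeta|\leqslant1/H$. Its outer unit normal is
\begin{equation} \label{normal}
N=\big((H+i\tau\nu)\zeta,\ \nu\big),\qquad\nu^2=\frac{1-H^2|\zeta|^2}{1+\tau^2|\zeta|^2}.
\end{equation}
Indeed, the radial component is found by integrating $\operatorname{div}N=2H$ over a disk, and the angular one by orthogonality to the rotation field. This sphere is embedded, analytic and invariant under all isometries fixing the origin. So there is a well defined sphere $S(o)$ with any centre $o\in\E$.

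The momentum of the normal at $p\in S(o)$ vanishes on the rotation field about the vertical line through $o$. It is therefore the momentum of a unique vector $G(p)\in\rmT_o\E$. For $A\in\rmT_o\E$ we set $J_A=\langle K_A,N\rangle=\langle A,G\rangle$.

\begin{lemma} \label{lem:gauss}
The map $G$ is a diffeomorphism from $S(o)$ onto $\rmU_o\E$. The kernel of the Jacobi operator $L_S$ of $S(o)$ is $\{J_A\}$, and the map sending $A$ to the $1$-jet of $J_A$ at any given point is an isomorphism.
\end{lemma}

\begin{proof}
For the sphere centred at the origin, \eqref{momentum} and \eqref{normal} give
$$G=\big((H-i\tau\nu)\zeta,\ \nu\big).$$
This is a bijection onto the unit sphere. It is regular off the equator by \eqref{normal}. It is regular on the equator because $\nu$, a non-zero rotationally invariant Jacobi function, has a simple zero there. The statement on jets follows.

The kernel is known \cite{TU}, and we recall the argument. In each Fourier mode it has dimension at most one. The functions $\nu$ and $G_h$ account for the modes $0,\pm1$. Since $G_h$ vanishes only at the poles, it is the ground state of its mode, so $-L_S$ is positive on all higher modes.
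\end{proof}

Define $\sigma:\rmU\E\to\rmU\E$ by $\sigma(G(p))=N(p)$ for $o\in\E$ and $p\in S(o)$. This bijection commutes with isometries and preserves momenta. Hence $\sigma^*\lambda$ and $\lambda$ agree on the lifts of Killing fields. Both vanish on the fibres $\rmU_o\E$, so $\sigma^*\lambda=\lambda$. Since $\lambda$ is a contact form, $\sigma$ is a diffeomorphism.

\begin{defn}
The \emph{step map} with half-gap $\delta\in\R$ is
$$\Psi_\delta(X)=-\sigma^{-1}\big(-\mathrm g_{2\delta}(\sigma(X))\big).$$
\end{defn}

The spheres centred at the base points of $X$ and $\Psi_\delta(X)$ face each other at signed distance $2\delta$. The map $\Psi_\delta$ is analytic, commutes with isometries and preserves momenta. It satisfies $\Psi_\delta(-\Psi_\delta(X))=-X$ and, as a map of $(X,\delta)$,
\begin{equation} \label{action}
\Psi^*\lambda=\lambda+2\,\rmd\delta.
\end{equation}
On the vectors $\xi$ it is the vertical translation by $\ell_1+2\delta$, where $\ell_1$ is the height of the sphere.

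\subsection{Helical chains}

Assume that $\tau\neq0$, and let $I$ be the interval of those $\nu\in(0,1)$ with $4\tau^2\nu^2+\kappa(1-\nu^2)>0$. For $\nu\in I$ let $\cO_\nu$ be the set of unit vectors of slope $\nu$ whose momentum vanishes on all the $K_w$. By \eqref{momentum} it is given by
$$X_h=\frac{2i\tau\nu\zeta}{1-\kappa|\zeta|^2/4},\qquad|\zeta|=\varrho(\nu),$$
where $\varrho(\nu)$ is determined by $|X_h|^2=1-\nu^2$. The radius of this cylinder tends to $0$ as $\nu\to1$, and to infinity at the other end of $I$.

Let $X(\nu,\varphi,h)\in\cO_\nu$ be the vector based at $(\varrho(\nu)e^{i\varphi},h)$. Since $\Psi_\delta$ preserves $\cO_\nu$ and commutes with screw motions, there are analytic functions $\alpha,\ell$ of $(\nu,\delta)$ such that
\begin{equation} \label{screw}
\Psi_\delta\big(X(\nu,\varphi,h)\big)=X(\nu,\varphi+\alpha,h+\ell).
\end{equation}

\begin{lemma} \label{lem:helix}
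Set $M(\nu)=\tau\nu\varrho^2/(1-\kappa\varrho^2/4)$. Then
\begin{equation} \label{first}
M\alpha_\nu+\nu\ell_\nu=0,\qquad M\alpha_\delta+\nu\ell_\delta=2.
\end{equation}
There is an open interval in $I$ on which, for $\delta=0$, we have $\ell>0$, $\alpha_\nu\neq0$, and $\ell/\ell_1=f(\alpha/\pi)$ for a function $f$ with $f''\neq0$.
\end{lemma}

\begin{proof}
On the union of the $\cO_\nu$ we have $\lambda=M\,\rmd\varphi+\nu\,\rmd h$, so \eqref{first} follows from \eqref{action}.

Let $\delta=0$. Two consecutive centres do not lie on the same vertical line. Otherwise, in coordinates centred on that line, \eqref{normal} would give $(H+i\tau\nu)\zeta=-(H-i\tau\nu)\zeta$ at the contact point, forcing $\zeta=0$ and $\nu=1$. So $\alpha\notin2\pi\Z$. On the other hand the distance between the centres is bounded, so $e^{i\alpha}\to1$ when the radius of the cylinder tends to infinity. Hence $\alpha(\cdot,0)$ is not constant.

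Next, $\ell\to\ell_1>0$ as $\nu\to1$. Finally, where $\alpha_\nu\neq0$ we have $f'=-\pi M/(\nu\ell_1)$, which is not constant. We conclude by analyticity.
\end{proof}

\section{The gluing theorem} \label{sec:gluing}

We consider finite connected graphs without loops. Edges are oriented, and $\bar e$ is the edge opposite to $e$.

\begin{defn}
A \emph{configuration} assigns a centre $o_v\in\E$ to each vertex $v$, and a vector $X_e\in\rmU\E$ and a \emph{size} $\eps_e=\eps_{\bar e}\in\R\setminus\{0\}$ to each edge $e$, in such a way that
$$X_{\bar e}=-\Psi_{\delta_e}(X_e),\qquad\delta_e=\eps_e\log\frac2{|\eps_e|}.$$
If $e$ starts at $v$, the base point $o_e$ of $X_e$ is required to be close to $o_v$. The \emph{offset} $a_e\in\rmT_{o_v}\E$ and the \emph{imbalance} $b_v\in\rmT_{o_v}\E$ are defined by
$$o_e=\exp_{o_v}(a_e),\qquad\langle b_v,A\rangle=\sum_{e\text{ starting at }v}\eps_e\,\mu_{X_e}(K_A).$$
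Set $\eps=\max|\eps_e|$. For $\gamma>0$, the configuration is \emph{$\gamma$-admissible} if $|\eps_e|\geqslant\gamma\eps$ and $|a_e|\leqslant\eps^{3/4}$ for all $e$, and if the vectors $X_e$ of distinct edges starting at the same vertex are at distance at least $\gamma$ in $\rmU\E$.
\end{defn}

\begin{thm} \label{thm:gluing}
For each $\gamma>0$ there are $\eps_0,C_0>0$, independent of the graph, with the following property. To each $\gamma$-admissible configuration with $\eps<\eps_0$ one can associate vectors $\hat a_e,\hat b_v\in\rmT_{o_v}\E$ such that:
\begin{itemize}
\item[(a)] they depend continuously on the configuration, and equivariantly under isometries and graph automorphisms;
\item[(b)] $|\hat a_e|\leqslant C_0\eps$ and $|\hat b_v|\leqslant C_0\eps^2$;
\item[(c)] if $a_e=\hat a_e$ for all $e$, and $b_v=\hat b_v$ for all $v$ with at most one exception, then there is a compact connected oriented immersed CMC $H$ surface whose genus is the first Betti number of the graph. Its area is at least $C_0^{-1}$ times the number of vertices.
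\end{itemize}
\end{thm}

The proof occupies the rest of this section. All constants depend only on $\kappa,\tau,H,\gamma$; note that $\gamma$ bounds the valence. We write $\cH=\operatorname{div}N$, so that the equation to be solved is $\cH=2H$.

\subsection{The approximate surface}

Fix a small $r_0>0$. For an edge $e$ starting at $v$, let $Z_e=\mathrm g_{\delta_e}(\sigma(X_e))$, with base point $x_e$. Take normal coordinates $(y,t)\in\C\times\R$ at $x_e$ with $\partial_t=Z_e$ at the origin. By the Gauss lemma, $S(o_e)$ and $S(o_{\bar e})$ contain graphs
$$t=-\delta_e+q_-(y),\qquad t=\delta_e+q_+(y),\qquad|y|\leqslant10r_0,$$
with $q_\pm=O(|y|^2)$. Let $\psi$ be a cutoff equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The \emph{neck} is
$$y=|\eps_e|\cosh(s)e^{i\theta},\qquad t=\eps_es+\psi(-s)q_-(y)+\psi(s)q_+(y).$$
For either sign of $\eps_e$, it has a unit normal close to $\partial_t$ on the end $s<0$ and close to $-\partial_t$ on the end $s>0$. This agrees with the outer normals of both spheres.

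Set $r=|y|$. For $s\leqslant-2$ the neck is the graph of $-\delta_e+q_-+\phi$, where
\begin{equation} \label{phi}
\phi=\delta_e-\eps_e\operatorname{arccosh}\frac r{|\eps_e|},\qquad|\phi|\leqslant C\eps|\log r|,\qquad|D^j\phi|\leqslant C_j\frac\eps{r^j}\quad(j\geqslant1).
\end{equation}
The sphere $S(o_e)$ is the normal graph of $J_{a_e}+O(|a_e|^2)$ over $S(o_v)$. So, where $r$ is comparable to $r_0$, the neck is the normal graph over $S(o_v)$ of a function $f_e=J_{a_e}+O(\eps)$, with all derivatives.

Let $p_e$ be the point of $S(o_v)$ nearest to $x_e$. We choose non-negative cutoffs on $S(o_v)$, defined by fixed formulas in terms of the distances to the points $p_e$. The function $\chi_e$ equals $1$ within distance $r_0$ of $p_e$ and vanishes beyond $2r_0$. The function $\chi_v$ vanishes within distance $3r_0$ of the $p_e$ and equals $1$ beyond $4r_0$.

We join the necks by the normal graphs of $\sum_e\chi_ef_e$ over the spheres. This gives a compact oriented immersed surface $\Sigma$ of the required genus. Away from the necks we identify $\Sigma$ with the spheres by normal projection.

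We replace $r$ by $\min(r,r_0)$ and extend it by $r_0$ to all of $\Sigma$. Rescaled by $1/r(p)$ near any point $p$, the surface and the ambient metric have uniformly bounded geometry. Let $\|u\|_{j,\beta}$ be the supremum over $p$ of $r(p)^{-\beta}$ times the $C^{j,1/2}$ norm of $u$ on a ball of fixed small radius about $p$, in the rescaled metric.

\begin{lemma} \label{lem:error}
On $\Sigma$ we have $\cH-2H=\cE-\sum_eL_S(\chi_eJ_{a_e})$, where
$$|\cE|+r|\nabla\cE|\leqslant C\big(\eps^2r^{-2}+\eps|\log r|\big).$$
In particular $\|\cE\|_{0,-1/2}\leqslant C\eps^{1/2}$.
\end{lemma}

\begin{proof}
The function $L_S(\chi_eJ_{a_e})$ is supported where $\chi_e$ is not constant. Where $r$ is comparable to $r_0$, the estimate follows by linearizing at $S(o_v)$. For $|s|\leqslant2$, the neck rescaled by $1/|\eps_e|$ is $O(\eps)$-close to a Euclidean catenoid, so $\cE=O(1)$.

Let $s\leqslant-2$. For a graph $t=f(y)$ we have
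$$\cH(f)=\cH_0(f)+P^{ij}(y,f,Df)f_{ij}+P^0(y,f,Df).$$
Here $\cH_0(f)=-\Delta f+O(|Df|^2)D^2f$ is the Euclidean operator. The coefficients $P^{ij}$ vanish to second order, and $P^0$ to first order, at $(y,f)=0$. On the neck $|f|\leqslant Cr$, and $\cH_0(\phi)=0$. Comparing with the graph of $-\delta_e+q_-$, on which $\cH=2H$, we get
$$\cE=\big(\cH_0(q_-+\phi)-\cH_0(q_-)-\cH_0(\phi)\big)+O\big(r^2|D^2\phi|+r|D\phi|+|\phi|\big).$$
The first term is at most
$$C\big(|Dq_-|+|D\phi|\big)\big(|D\phi||D^2q_-|+|Dq_-||D^2\phi|\big)\leqslant C\Big(r+\frac\eps r\Big)\frac\eps r.$$
We conclude with \eqref{phi}. Each differentiation costs at most a factor $C/r$.
\end{proof}

\subsection{The linear problem}

Given vectors $A_e,B_v\in\rmT_{o_v}\E$, we set
$$W(A,B)=\sum_eL_S(\chi_eJ_{A_e})+\sum_v\chi_vJ_{B_v},$$
and we write $|A|,|B|$ for the maximum norms. A function $u$ on $\Sigma$ is \emph{normalized} if:
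\begin{itemize}
\item $\int_{S(o_v)}\chi_vJu=0$ for every $v$ and every Jacobi function $J$ of $S(o_v)$;
\item on each neck, $\int_{|s|\leqslant1}Ju\,\rmd s\,\rmd\theta=0$ for every $J$ in the $6$-dimensional space of solutions, with Fourier modes $0,\pm1$, of
\begin{equation} \label{catenoid}
J_{ss}+J_{\theta\theta}+2\cosh^{-2}(s)J=0.
\end{equation}
\end{itemize}
Let $L$ be the Jacobi operator of $\Sigma$.

\begin{lemma} \label{lem:linear}
If $\eps$ is small, then for each $f\in C^{0,1/2}(\Sigma)$ the equation $Lu+W(A,B)=f$ has a unique solution $(u,A,B)$ with $u$ normalized, and
$$\|u\|_{2,3/2}+|A|+|B|\leqslant C\|f\|_{0,-1/2}.$$
\end{lemma}

\begin{proof}
The number of normalizations equals the dimension of the space of pairs $(A,B)$. So the problem has index zero, and it suffices to prove the estimate.

Suppose that it fails. By Schauder estimates, there is a sequence of configurations, on possibly different graphs, and of solutions, such that $\eps\to0$, $\|f\|_{0,-1/2}\to0$ and
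$$\max\big\{\sup r^{-3/2}|u|,\ |A|,\ |B|\big\}=1.$$
After passing to a subsequence, one of three cases occurs.

\emph{Case 1: the maximum is attained by some $A_e$ or $B_v$, or at a point where $r$ stays bounded below.} In the limit we obtain a non-zero triple $(u,A,B)$ on one sphere punctured at distinct points $p_e$, with
$$L_SU=-\chi_vJ_B,\qquad U=u+\sum_e\chi_eJ_{A_e},\qquad|u|\leqslant Cr^{3/2}.$$
The bounded function $U$ extends across the punctures. Integrating against $J_B$ gives $B=0$. Then $U$ is a Jacobi function. It equals $u$ on the support of $\chi_v$, so $U=0$ by the normalization. Now $J_{A_e}=-u=O(r^{3/2})$ near $p_e$, so $A_e=0$ by Lemma \ref{lem:gauss}. Hence $u=0$ as well, a contradiction.

\emph{Case 2: it is attained at a point where $r\to0$ and $r/\eps\to\infty$.} After rescaling we obtain a non-zero harmonic function on $\C\setminus\{0\}$ bounded by $|y|^{3/2}$. Its Fourier expansion shows that this is impossible.

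\emph{Case 3: it is attained at a point where $r/\eps$ stays bounded.} We obtain a non-zero solution of \eqref{catenoid} bounded by $\cosh^{3/2}s$. In the mode $j$, with $|j|\geqslant2$, the solutions are spanned by $e^{\pm js}(j\mp\tanh s)$, and every non-zero combination grows too fast at one end. Only the modes $0,\pm1$ remain, and they are excluded by the normalization.
\end{proof}

\subsection{The nonlinear problem}

On the normal graph $\Sigma_u$ of $u$ we have $\cH(u)=\cH(0)-Lu+Q(u)$. After rescaling by $1/r$, the function $u$ has size $r^{1/2}\|u\|_{2,3/2}$. Hence, for small $u$ and $u'$,
$$\|Q(u)-Q(u')\|_{0,0}\leqslant C\big(\|u\|_{2,3/2}+\|u'\|_{2,3/2}\big)\|u-u'\|_{2,3/2}.$$
By Lemmas \ref{lem:error} and \ref{lem:linear} and the contraction principle, the equation
\begin{equation} \label{nonlinear}
Lu+W(\hat a,B)=\cE+Q(u)
\end{equation}
has a unique small solution $(u,\hat a,B)$ with $u$ normalized. It satisfies
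\begin{equation} \label{size}
\|u\|_{2,3/2}\leqslant C\eps^{1/2},\qquad|Q(u)|\leqslant C\eps.
\end{equation}
This defines the vectors $\hat a_e$. The surface $\Sigma_u$ is smooth and immersed, and on it
\begin{equation} \label{residual}
\cH-2H=\sum_eL_S(\chi_eJ_{\hat a_e-a_e})+\sum_v\chi_vJ_{B_v}.
\end{equation}
For a fixed graph, the surface $\Sigma$, the cutoffs and the normalizations depend smoothly and equivariantly on the configuration. By uniqueness, the solution depends continuously and equivariantly on it.

\subsection{The estimate of the offsets}

So far we only know that $|\hat a_e|\leqslant C\eps^{1/2}$. Fix a vertex $v$, and consider the part of $\Sigma$ around $S(o_v)$ bounded by the circles $s=-2$ of its necks. By \eqref{phi}, it is the normal graph over $S(o_v)$ of a function $f$ with
$$|f|+|\nabla f|+r|\nabla^2f|\leqslant C(\eps/r+\eps^{3/4}).$$
Under this identification $r$ is comparable to the distance to the set of points $p_e$, and \eqref{size} gives
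$$|(L-L_S)u|\leqslant C(\eps/r+\eps^{3/4})\,\eps^{1/2}r^{-1/2}.$$

Cut off $u$ in the regions $-3\leqslant s\leqslant-2$, where it is $O(\eps^2)$. We get a function $\tilde u$ on $S(o_v)$ that vanishes near each $p_e$. The cutoff adds to $L_S\tilde u$ a bounded term supported where $r$ is comparable to $\eps$. Set $U=\tilde u+\sum_e\chi_eJ_{\hat a_e}$. By \eqref{nonlinear}, \eqref{size} and Lemma \ref{lem:error}, we have $L_SU=\tilde f-\chi_vJ_{B_v}$ with
$$\int_{S(o_v)}\frac{|\tilde f|}r\leqslant C\eps+C\int_{\gamma\eps}^1\Big(\frac{\eps^2}{r^2}+\eps|\log r|+\frac{\eps^{3/2}}{r^{3/2}}+\frac{\eps^{5/4}}{r^{1/2}}\Big)\rmd r\leqslant C\eps.$$
Integrating against $J_{B_v}$ gives $|B_v|\leqslant C\eps$.

The Green function of $L_S$, on the orthogonal complement of the kernel, is bounded together with its gradient by $C/\mathrm{dist}$. Thus $U=U_0+J_A$, where the $L^1$ norm of $U_0$ and its $1$-jets at the $p_e$ are $O(\eps)$. The normalization gives $|A|\leqslant C\eps$. Since $U=J_{\hat a_e}$ near $p_e$, Lemma \ref{lem:gauss} yields $|\hat a_e|\leqslant C\eps$.

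\subsection{Balancing}

Let $\Sigma_v$ be the piece of $\Sigma_u$ around $S(o_v)$ bounded by the waists $\Gamma_e=\{s=0\}$, and let $\eta$ be its outer conormal. Close it up to a cycle by the cones $D_e$ over the $\Gamma_e$ with vertices $x_e$. For a Killing field $K$, the first variation formula and the divergence theorem give
\begin{equation} \label{flux}
-\int_{\Sigma_v}(\cH-2H)\langle K,N\rangle=\sum_e\Big(\int_{\Gamma_e}\langle K,\eta\rangle-2H\int_{D_e}\langle K,N\rangle\Big).
\end{equation}
By \eqref{size}, near $\Gamma_e$ the surface rescaled by $1/|\eps_e|$ is $O(\eps)$-close in $C^1$ to the catenoid. So, for $K=K_A$ with $A\in\rmT_{o_v}\E$, the term indexed by $e$ equals
$$2\pi\eps_e\mu_{Z_e}(K_A)+O(\eps^2|A|).$$
Moreover $\mu_{Z_e}=\mu_{X_e}$. We define $\hat b_v$ by setting \eqref{flux} equal to $2\pi\langle b_v-\hat b_v,A\rangle$. This proves (a) and (b).

Under the hypotheses of (c), formula \eqref{residual} reduces to $\cH-2H=\sum_v\chi_vJ_{B_v}$. If $b_v=\hat b_v$, then
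$$\int_{\Sigma_v}\chi_vJ_{B_v}\langle K_{B_v},N\rangle=0.$$
On the support of $\chi_v$ we have $\langle K_{B_v},N\rangle=J_{B_v}+O(\eps^{1/2}|B_v|)$, so $B_v=0$. The same argument then applies to the exceptional vertex, because the integral of $(\cH-2H)\langle K,N\rangle$ over the closed surface $\Sigma_u$ vanishes. Hence $\Sigma_u$ has constant mean curvature $H$. The area bound is clear, and Theorem \ref{thm:gluing} is proved. \qed

\section{Long chains} \label{sec:chains}

\subsection{Choice of the scales}

The numbers of spheres in the chains will come from the following lemma.

\begin{lemma} \label{lem:dirichlet}
Let $f$ be a smooth function on an open interval with $f''\neq0$. There are a constant $C$ and a sequence of integer triples $(n,m,k)$ such that $n\to\infty$, $m/n$ converges in the interval, and
$$D:=nf(m/n)-k\quad\text{satisfies}\quad0<|D|\leqslant C/n.$$
\end{lemma}

\begin{proof}
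Choose $x$ with $f'(x)=q/p$ rational, $p>0$, and set $y=f(x)-xq/p$. By Dirichlet's theorem there are arbitrarily large $n$, and integers $k_0$, with $|ny-k_0|\leqslant1/n$. Let $m$ be a multiple of $p$ with $|m-nx|\leqslant2p$, and let $k=k_0+mq/p$. Taylor's formula gives $D=ny-k_0+O(1/n)$. There are at least four choices of $m$, and $D$ is a strictly convex or strictly concave function of $m$. So some choice gives $D\neq0$.
\end{proof}

From now on, asymptotic notation refers to such a sequence, along which we may assume that $D$ has constant sign. Define $\eps_*\to0$ by
$$n\eps_*\log(1/\eps_*)=|D|.$$
Then $n^2\eps_*\leqslant C/\log(1/\eps_*)\to0$, and therefore
\begin{equation} \label{scales}
n\eps_*=o(|D|),\qquad n\eps_*=o(\sqrt{\eps_*}),\qquad|D|/n=o(\sqrt{\eps_*}).
\end{equation}

\subsection{Construction of a chain}

Suppose that an edge $e$, with $|\eps_e|$ comparable to $\eps_*$, arrives at a vertex $v$ of valence two, and let $e'$ be the next edge. Prescribe
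$$a_{\bar e}=O(\eps_*),\qquad a_{e'}=O(\eps_*),\qquad b_v=O(\eps_*^2)$$
by their components in an orthonormal frame with bounded derivatives. Then $a_{\bar e}$ determines $o_v$, the offset $a_{e'}$ determines $o_{e'}$, and $b_v$ determines the vector $\eps_{e'}X_{e'}$. We give $\eps_{e'}$ the sign of $\eps_e$. These data depend continuously on the prescribed ones, and
\begin{equation} \label{onestep}
\mathrm{dist}\big(X_{e'},\Psi_{\delta_e}(X_e)\big)=O(\eps_*),\qquad\eps_{e'}=\eps_e+O(\eps_*^2).
\end{equation}

A chain is thus determined by its first edge and by its offsets and imbalances. Assume that it has $O(n)$ edges and that the first size is $T\eps_*$, with $|T|$ bounded above and away from zero. Then all its sizes are $T\eps_*+O(n\eps_*^2)$, and all its half-gaps are
\begin{equation} \label{gaps}
\delta_e=T|D|/n+O(\eps_*).
\end{equation}

\subsection{Closing up}

Our configurations will have a finite group of symmetries, and will be built from two sets of parameters.

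The first, $\mathbf x$, ranges over a fixed closed ball $\mathcal B\subset\R^d$ with centre $\mathbf x_\infty$. It contains the initial data of the chains. The ball alone determines constants $\gamma$ and $C_1$ such that, for large $n$, the configurations are $\gamma$-admissible and satisfy $\eps\leqslant C_1\eps_*$.

The second, $\mathbf y$, lists the prescribed offsets and imbalances, one for each orbit of edges or vertices. The imbalance at one vertex fixed by the group may be omitted. Each entry ranges over the vectors fixed by the corresponding stabilizer, with $|a_e|\leqslant C_0C_1\eps_*$ and $|b_v|\leqslant C_0C_1^2\eps_*^2$. So $\mathbf y$ lies in a product of balls $\mathcal Y$, whose dimension grows with $n$.

\begin{lemma} \label{lem:closing}
Let $\Phi:\mathcal B\times\mathcal Y\to\R^d$ be continuous. Assume that on the set $\{\Phi=0\}$ the chains close up to a symmetric configuration, on a graph depending only on $n$, which varies continuously and has the offsets and imbalances $\mathbf y$. Assume also that $\Phi(\mathbf x,\mathbf y)-\mathbf M(\mathbf x-\mathbf x_\infty)\to0$ uniformly, for a fixed invertible matrix $\mathbf M$. Then, for large $n$, one of these configurations satisfies the hypotheses of Theorem \ref{thm:gluing}(c).
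\end{lemma}

\begin{proof}
By Theorem \ref{thm:gluing}(a) and (b), the vectors $\hat a_e,\hat b_v$ define a continuous map $\hat{\mathbf y}$ from the closed set $\{\Phi=0\}$ to $\mathcal Y$. Extend it to a continuous map $\mathcal B\times\mathcal Y\to\mathcal Y$ by Tietze's theorem. For large $n$, the map
$$(\mathbf x,\mathbf y)\mapsto\big(\mathbf x-\mathbf M^{-1}\Phi(\mathbf x,\mathbf y),\ \hat{\mathbf y}(\mathbf x,\mathbf y)\big)$$
sends $\mathcal B\times\mathcal Y$ to itself. By Brouwer's theorem it has a fixed point. There $\Phi=0$ and $\mathbf y=\hat{\mathbf y}$, and equivariance gives the equalities at the remaining edges and vertices.
\end{proof}

\section{Surfaces in $\nil$ and $\psl$} \label{sec:twisted}

In this section $\tau\neq0$ and $g\geqslant2$. We join two spheres by one vertical chain and $g$ helical chains. This graph has first Betti number $g$.

Apply Lemma \ref{lem:dirichlet} to the function $f$ of Lemma \ref{lem:helix}. We obtain integers $n,m,k$ and slopes $\nu_0\to\nu_*\in I$ with
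\begin{equation} \label{resonance}
n\alpha(\nu_0,0)=\pi m,\qquad n\ell(\nu_0,0)-k\ell_1=\ell_1D.
\end{equation}
Moreover $\alpha_\nu(\nu_*,0)\neq0$, and $k/n$ tends to a number $k_*>0$. The parameters are $\mathbf x=(x,T)$, and we set $\nu=\nu_0+x\sqrt{\eps_*}$. Components refer to the frame $(V_1,V_2,V_3)$.

\subsection{The configuration}

Centre a vertex $v_0$ at the base point of $X(\nu,0,0)$. Let $\mathcal A$ be the vertical line through this point, and $R$ the rotation of angle $2\pi/g$ about $\mathcal A$. The following edges start at $v_0$, with prescribed offsets:
\begin{itemize}
\item an edge of size $T\eps_*$ whose vector has the same components as $X(\nu,0,0)$, together with its images under the powers of $R$;
\item an edge with vector $\xi$, based on $\mathcal A$.
\end{itemize}
The imbalance $b_{v_0}$ is vertical by symmetry. Prescribing it fixes the size of the last edge, which is $-g\nu T\eps_*+O(\eps_*^2)$.

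Continue the first edge to a chain of $n$ edges, ending at a vertex $v_1$. Continue the last one along $\mathcal A$ to a chain of $k$ edges, ending at a vertex $v_2$. The centres of $v_1$ and $v_2$ are given by the prescribed final offsets.

Let $e$ be the edge arriving at $v_1$. Let $U$ be a horizontal unit vector at $o_{v_1}$, and $\rho$ the half-turn about the geodesic $\mathcal C$ tangent to $U$. If the chain is continued by its image under $\rho$, then
$$b_{v_1}=2\eps_e\,\mu_{X_{\bar e}}(K_U)\,U.$$
The horizontal part of $X_{\bar e}$ is bounded away from zero. So we can choose $U$ continuously, orthogonal to $X_{\bar e}$ up to $O(\eps_*)$, in such a way that $\langle b_{v_1},U\rangle$ has its prescribed value.

\emph{The closing condition is that $\mathcal C$ passes through $o_{v_2}$.} When it holds, $R$ and $\rho$ generate a dihedral group of order $2g$. The images of the two chains then form a configuration in which $v_0$ and $\rho(v_0)$ are joined by $g$ paths of $2n$ edges and one path of $2k$ edges. The whole group fixes $v_2$, and it fixes no non-zero vector there, so $b_{v_2}=\hat b_{v_2}=0$. The configuration is admissible because $0<\nu_*<1$ and $T$ will stay away from zero.

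\subsection{The closing equations}

For small $w\in\C$, the vectors $\exp(K_w)\cdot X(\nu,\varphi,h)$ provide local coordinates $(w,\nu,\varphi,h)$ on $\rmU\E$. For $\nu$ near $\nu_*$ they are locally bi-Lipschitz, uniformly in $(\varphi,h)\in\R^2$. In these coordinates $\Psi_\delta$ fixes $w$ and $\nu$, and acts on $(\varphi,h)$ as in \eqref{screw}.

By \eqref{onestep}, each vertex of the helical chain changes the coordinates by $O(\eps_*)$. So along this chain $w=O(n\eps_*)$, and by \eqref{scales} the slopes are
$$\nu_i=\nu+O(n\eps_*)=\nu_0+(x+o(1))\sqrt{\eps_*},\qquad1\leqslant i\leqslant n.$$
The final angle and height are
$$\varphi=\sum_i\alpha(\nu_i,\delta_i)+O(n\eps_*),\qquad h=\sum_i\ell(\nu_i,\delta_i)+O(n\eps_*).$$

On bounded arcs, $\mathcal C$ is $O(n\eps_*)$-close to the horizontal geodesic $\{\zeta\in e^{i\varphi}\R,\ x_3=h\}$. The line $\mathcal A$ lies over $\zeta=\varrho(\nu)>0$. Hence there is a continuously varying angle
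$$\Phi_1=\varphi-\pi m+O(n\eps_*)$$
such that $\mathcal C$, rotated by $-\Phi_1$ about the $x_3$-axis, meets $\mathcal A$. It does so at height $h+O(n\eps_*)$. Let $\Phi_2$ be this height minus that of $o_{v_2}$. By \eqref{gaps}, applied to the vertical chain,
$$\Phi_2=h-k\big(\ell_1-2g\nu T|D|/n\big)+O(n\eps_*).$$
The closing condition holds when $\Phi_1=\Phi_2=0$.

Expand $\alpha$ and $\ell$ to first order at $(\nu_0,0)$. Each remainder is $O(\eps_*)$. From \eqref{resonance}, \eqref{gaps} and \eqref{scales} we get
$$\frac{\Phi_1}{n\sqrt{\eps_*}}\longrightarrow\alpha_\nu(\nu_*,0)\,x.$$
In the combination $M(\nu_0)\Phi_1+\nu_0\Phi_2$, the terms linear in $\nu_i-\nu_0$ cancel exactly, by \eqref{first}. What remains is
$$\nu_0\ell_1D+2\sum_i\delta_i+2g\nu_0\nu\frac knT|D|+O(n\eps_*).$$
Since $n\eps_*=o(|D|)$, it follows that
$$\frac{M(\nu_0)\Phi_1+\nu_0\Phi_2}{|D|}\longrightarrow\pm\nu_*\ell_1+2\big(1+gk_*\nu_*^2\big)T.$$

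The two limits form an invertible affine map of $(x,T)$, whose zero $(0,T_\infty)$ has $T_\infty\neq0$. We take for $\mathcal B$ the ball of radius $|T_\infty|/2$ about this zero. All the estimates are uniform on $\mathcal B\times\mathcal Y$. Lemma \ref{lem:closing} and Theorem \ref{thm:gluing} now give a compact CMC $H$ surface of genus $g$ for every large $n$ in the sequence, and the areas tend to infinity. This proves the Theorem for $\tau\neq0$. \qed

\section{Surfaces in $\h^2\times\R$} \label{sec:product}

In this section $\tau=0$ and $g\geqslant3$. The vertical plane $\Pi=\{x_2=0\}$ is flat and is the fixed set of a reflection. We identify it with $\R^2$. All centres and vectors will lie in $\Pi$, and the reflection is included in the symmetry group.

For a unit vector $X$ at $o\in\Pi$, the vector $\sigma(X)$ is parallel to $X$ and based at a point $o+p(X)$. By Lemma \ref{lem:gauss}, the curve $p$ is closed and has positive curvature. It is symmetric about both coordinate axes. The map $\Psi_\delta$ translates $X$ by $2p(X)+2\delta X$.

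Let $\|\cdot\|$ be the norm whose unit circle is $2p$. For $z\neq0$, let $X(z)$ be the unit vector such that $p(X(z))$ is a positive multiple of $z$. Then
$$\nabla\|z\|=X(z)/c(z),\qquad c(z)=\langle2p(X(z)),X(z)\rangle>0,$$
and the Hessian of $\|z\|$ has rank one, with kernel $\R z$.

\subsection{Wheels}

A \emph{wheel} has a hub at the origin and rim vertices $P_j$, $j\in\Z/g\Z$, each joined to the hub and to $P_{j\pm1}$. Its first Betti number is $g$. We require $P_{-j}$ to be the mirror image of $P_j$ in the vertical axis; this mirror extends to an isometry of $\E$.

Such wheels $P$ form a vector space of dimension $g$. Their sides fall into $g+1$ symmetry classes $e$, of cardinality $m_e\in\{1,2\}$. Let $z_e(P)$ be the vector of one side in the class $e$, and set $\cL(P)=(\|z_e(P)\|)_e\in\R^{g+1}$.

\begin{lemma} \label{lem:wheel}
Near a regular polygon centred at the hub, $\cL$ is an immersion onto a piece of a conical hypersurface. The normal vector $\omega$ of this hypersurface has no zero entry, and its second fundamental form is not zero.
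\end{lemma}

\begin{proof}
The three sides at a rim vertex are pairwise non-parallel, and so are the corresponding vectors $X(z)$. A variation in the kernel of $\rmd\cL$ fixes $P_0$, which can only move along its spoke. If it fixes $P_{j-1}$, then it fixes $P_j$. So $\cL$ is an immersion, and it is homogeneous of degree one.

The equation $\sum\omega_e\rmd\cL_e=0$ says that the forces $\pm(\omega_e/m_e)\nabla\|z\|$ carried by the sides balance at every rim vertex. If one of the three forces at a vertex vanishes, so do the other two. This propagates around the rim and gives $\omega=0$.

Finally, move only $P_1$ and its mirror image. On these variations $\sum\omega_e\rmd^2\cL_e$ is a combination, with non-zero coefficients, of two or three rank one quadratic forms on $\R^2$ with distinct kernels. So it is not zero.
\end{proof}

Choose rational vectors $E_1,E_2,E_3\in\R^{g+1}$ close respectively to a point of the hypersurface, to a tangent vector on which the second fundamental form is not zero, and to $\omega$. The plane $E_1+xE_2+yE_3$ cuts the hypersurface along a curve $y=f(x)$ with $f''\neq0$. After multiplying the $E_i$ by a common integer, we may assume that their entries are even integers.

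Lemma \ref{lem:dirichlet} then provides wheels $P^0$, with $P^0/n\to P^*$, and even positive integers $k_e$, such that
$$(k_e)_e=nE_1+mE_2+kE_3=\cL(P^0)-DE_3.$$
The conclusions of Lemma \ref{lem:wheel} hold at $P^*$, and $E_3$ is transverse to the hypersurface there. We set $c_e=c(z_e(P^*))$.

\subsection{The closing equations}

The parameters are $\mathbf x=(\dot P,(\theta_e),(T_e))$. Place the hub and the rim vertices according to $P=P^0+|D|\dot P$. From the initial vertex of the chosen side in the class $e$, start a chain of $k_e$ edges. Its first size is $T_e\eps_*$, and its first direction is $X(z_e(P))$ turned by the angle $\theta_e\sqrt{\eps_*}$. The other chains are the mirror images of these.

By \eqref{onestep} and \eqref{scales}, all the directions $X_i$ of this chain make an angle $(\theta_e+o(1))\sqrt{\eps_*}$ with $X(z_e(P))$. The vector from its first centre to its last one is
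$$z'_e=\sum_i\big(2p(X_i)+2\delta_iX_i\big)+O(n\eps_*).$$
Taylor's formula and \eqref{gaps} show that the angle from $X(z_e(P))$ to $X(z'_e)$ is $(\theta_e+o(1))\sqrt{\eps_*}$, and that
$$\|z'_e\|=k_e+\frac{2k_e}{nc_e}T_e|D|+o(|D|).$$

We impose three groups of equations: these angles vanish; $\|z'_e\|=\|z_e(P)\|$; and the imbalances at the rim vertices have their prescribed values. The hub is the exceptional vertex of Theorem \ref{thm:gluing}(c). For $A$ tangent to $\Pi$ the field $K_A$ is constant along $\Pi$, so an imbalance is just a sum of sizes times directions. It is therefore defined even when the chains do not close up.

When $g$ is odd, one horizontal side is its own mirror image. For this side we build only the first $k_e/2$ edges, and complete them by reflection. The first equation is replaced by the requirement that the imbalance at the middle vertex have its prescribed value. This prescribes a slope $O(\eps_*)$ for the last direction. In the second equation, $z'_e$ is replaced by twice the horizontal part of the displacement. Both equations keep the same asymptotic form.

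Divide the three groups by $\sqrt{\eps_*}$, $|D|$ and $\eps_*$ respectively. They converge uniformly to the square affine system
$$\theta_e=0,\qquad\frac{2\cL_e(P^*)}{c_e}T_e-\rmd\cL_e(\dot P)=\pm(E_3)_e,\qquad\sum_em_ec_eT_e\,\rmd\cL_e=0,$$
where $\rmd\cL$ is taken at $P^*$.

This system is invertible. Indeed, in the homogeneous system, multiplying the second equations by $m_ec_eT_e$ and summing gives $\sum m_e\cL_e(P^*)T_e^2=0$. So $T=0$, and then $\dot P=0$ because $\cL$ is an immersion.

The solution $\mathbf x_\infty$ of the full system has $T\neq0$, since $E_3$ is transverse. The vector $(m_ec_eT_e)_e$ is then a non-zero multiple of $\omega$, so no $T_e$ vanishes, by Lemma \ref{lem:wheel}. Hence the configurations given by a small ball $\mathcal B$ about $\mathbf x_\infty$ are admissible. Lemma \ref{lem:closing} and Theorem \ref{thm:gluing} give compact CMC $H$ surfaces of genus $g$ whose areas tend to infinity. This completes the proof of the Theorem. \qed

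\end{document}
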